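\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sg}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Unitary truncations, almost commuting unitary matrices and surface groups}
\author{Claude}
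\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

We determine the optimal rate in Halmos' problem for two almost commuting unitary matrices.
If their commutator has operator norm $\delta$ and their winding number vanishes, there is a
commuting unitary pair at distance at most $C\delta^{1/2}$, with $C$ independent of the
dimension. The proof combines two unitary truncations, made at different places of the
spectrum, with the Kachkovskiy--Safarov estimate for almost normal matrices.

A second argument gives the same estimate for the fundamental group of a closed orientable
surface of any higher genus. Thus, for all these groups, the winding number is the only
obstruction to correcting an almost representation without enlarging the space. The exponent
$1/2$ is optimal in every genus.

As an application, a gapped lattice Hamiltonian on a torus with zero Bott index has a Wannier
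basis whose second moments are bounded independently of the size of the torus. No periodicity
is needed.

\end{abstract}

\noindent{\it (2020) AMS Mathematics Subject Classification}: 47A55, 15A27, 46L05.

\section{Introduction}

In \cite{CMV}, Cantero, Moral and Vel\'azquez studied a five-diagonal unitary matrix by cutting
it into pieces which are again unitary. An orthogonal truncation destroys unitarity, but moving
one Schur parameter to the unit circle $\T$ splits the matrix into two unitary blocks and alters
only the entries next to the cut. The cut can create spurious spectrum, which they discard by
comparing truncations made at different places. Here we carry this method to a problem about
almost commuting matrices. We first recall the problem and what is known about it.

Let $F$ be the free group on $a_1,b_1,\dots,a_g,b_g$, $g\geq1$, and let
$$
r:=a_1b_1a_1^{-1}b_1^{-1}\cdots a_gb_ga_g^{-1}b_g^{-1}.
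$$
The quotient $\Gamma_g$ of $F$ by the relation $r=1$ is the fundamental group of the closed
orientable surface of genus $g$. A homomorphism $\rho\colon F\to U(n)$ is a choice of $2g$
unitary matrices, and it is a representation of $\Gamma_g$ when $\rho(r)=1$. With $\|\cdot\|$
the operator norm, we set $d(\rho,\rho'):=\max_s\|\rho(s)-\rho'(s)\|$, where $s$ runs over the
generators. The question is whether a small defect $\delta=\|\rho(r)-1\|$ forces $\rho$ to be
close to a representation of $\Gamma_g$, uniformly in $n$, and how close. For $g=1$, $\rho$ is a
pair $(U,V)$ of unitary matrices and $\delta$ is the norm of $[U,V]:=UV-VU$. This is the unitary
version of the problem of Halmos \cite{Ha}.

There is an obstruction, which goes back to Kazhdan \cite{Ka} and Voiculescu \cite{Vo} (see also
\cite{EL}). Since $\det\rho(r)=1$, for $\delta<2$ the principal logarithm defines an integer
$$
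\omega(\rho):=\frac1{2\pi i}\tr\log\rho(r),
$$
called the winding number. It is additive under direct sums and continuous in $\rho$. Joining
each $\rho(s)$ to $\rho'(s)$ by a shortest geodesic, we see that
\begin{equation}\label{HOM}
\|\rho(r)-1\|+4g\,d(\rho,\rho')<2 \quad\Rightarrow\quad \omega(\rho')=\omega(\rho).
\end{equation}
So, $\rho$ can be close to a representation only if $\omega(\rho)=0$.

For two Hermitian matrices there is no obstruction. This is Lin's theorem \cite{Li}, made
quantitative by Hastings \cite{Has} and, with the optimal exponent $1/2$, by Kachkovskiy and
Safarov \cite{KS}. For two unitary matrices, Gong and Lin \cite{GL} and Eilers, Loring and
Pedersen \cite{ELP} proved that $\omega=0$ is sufficient, without a rate. The best rate known to
us is $\delta^{1/30}$, due to Dor-On, Hall and Kachkovskiy \cite{DHK}. Like them, we reduce the
problem to the case where one matrix has a spectral gap. The difficulty is to do this without
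increasing the order of the commutator.

Less is known for $g\geq2$. The obstructions are studied in \cite{ESS,Da}. Willett \cite{Wi}
proved that their vanishing is sufficient in a weak sense, where an auxiliary representation is
added to $\rho$ before perturbing it. As far as we know, it has been open whether this summand
can be removed, even without a rate.

In this paper we prove that, for every $g\geq1$ and every $n$,
\begin{equation}\label{MAIN}
\omega(\rho)=0 \quad\Rightarrow\quad
\min_{\rho'(r)=1}d(\rho,\rho')\leq C_g\,\|\rho(r)-1\|^{1/2},
\end{equation}
and that the exponent cannot be improved.

Section 2 constructs the unitary truncations. A matrix $U$ that almost commutes with $V$ behaves
like a band matrix with respect to the spectral decomposition of $V$. When a certain index
vanishes, we split $U$ into two unitary blocks by a change which is large in norm but is
concentrated at the cuts, and which keeps the commutator of order $\delta$.

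In Section 3 we prove (\ref{MAIN}) for $g=1$ (Theorem \ref{TORUS}). The first truncation gives a
commuting pair which is a good approximation away from the cuts. This pair tells us how to make
a second truncation, at a different place, which costs only $\delta^{1/2}$ in norm.

Section 4 deals with $g\geq2$ (Theorem \ref{GENUS}), and also covers non-zero winding numbers.
No spectral variable is available for cutting, and the argument is independent of the previous
sections. It uses the negative Euler characteristic of the surface, so it does not apply to the
torus.

Section 5 applies the case $g=1$ to Wannier bases, where the exponent $1/2$ is exactly the one
that gives bounds independent of the size of the system.

\section{Unitary truncations of almost commuting matrices}

We denote by $C$ positive constants which may change from line to line. They are absolute,
except in Section 4, where they may depend on $g$. A quantity is called small if it lies below a
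suitable constant of the same kind. We write $\|\cdot\|_1$ for the trace norm, and
$\one_{H>t}$, etc., for the spectral projections of a Hermitian matrix $H$.

Two standard estimates will be used repeatedly. If $H$ is Hermitian, $V$ is unitary,
$f\in C^2(\R)$ with $f',f''\in L^2(\R)$, and $\varphi\in C^\infty(\T)$, then
\begin{equation}\label{LIP}
\|[f(H),T]\|\leq c_f\|[H,T]\|,\qquad \|[\varphi(V),T]\|\leq c_\varphi\|[V,T]\|,
\end{equation}
and the same holds for the trace norm. This follows by Fourier expansion from
$\|[e^{itH},T]\|\leq|t|\,\|[H,T]\|$ and $\|[V^k,T]\|\leq|k|\,\|[V,T]\|$. Also, for Hermitian
$A,B$, possibly acting on different spaces,
\begin{equation}\label{SYL}
A\geq t>0,\quad B\leq0 \quad\Rightarrow\quad \|T\|\leq t^{-1}\|TA-BT\|,
\end{equation}
because $T=\int_0^\infty e^{sB}(TA-BT)e^{-sA}\,ds$.

Given a unitary matrix $V$, we set
$$
X:=\im V,\qquad Y:=\re V,\qquad P:=\one_{X\geq0},\qquad J:=\one_{Y\geq0}.
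$$
The projection $P$ cuts the spectrum of $V$ at $\pm1$, while $J$ cuts it at $\pm i$. The first
lemma says that a matrix concentrated at the first pair of cuts does not feel the second one.

\begin{lem}\label{FAR}
If $\|[T,V]\|\leq\epsilon$ and $\|TX^2\|\leq\epsilon$, then $\|[T,J]\|\leq3\epsilon$.
\end{lem}

\begin{proof}
The commutators of $T$ with $V^*$, $X$ and $Y$ have norm at most $\epsilon$, so
$\|X^2T\|\leq3\epsilon$. Since $X^2=1-Y^2$,
$$
2J-1=Y+X^2G,\qquad G:=(2J-1)(1+|Y|)^{-1},
$$
where $G$ is a contraction that commutes with $X$. Hence,
$2\|[T,J]\|\leq\|[T,Y]\|+\|TX^2\|+\|X^2T\|\leq5\epsilon$.
\end{proof}

For the rest of the section $U,V$ are unitary, $\|[U,V]\|\leq\delta$ with $0<\delta\leq1/100$,
and $Q:=U^*PU$.

\begin{lem}\label{LOC}
The difference $D:=P-Q$ satisfies
$$
\|[D,V]\|\leq2\delta,\qquad \|DX^2\|\leq4\delta,\qquad \|DXD\|\leq4\delta.
$$
Moreover, $\|[Q,J]\|\leq12\delta$.
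\end{lem}

\begin{proof}
$Q$ commutes with $U^*VU$, which is within $\delta$ of $V$. This gives the first bound.

Let $X':=U^*XU$, so that $Q=\one_{X'\geq0}$ and $\|X-X'\|\leq\delta$. For $t>0$, the matrix
$T:=D\one_{X>t}=(1-Q)\one_{X>t}$ satisfies $TX-X'T=(1-Q)(X-X')\one_{X>t}$. Regarding $T$ as a map
from $\ran\one_{X>t}$ to $\ran(1-Q)$, we get $\|T\|\leq\delta/t$ from (\ref{SYL}). The same bound
holds for $D\one_{X<-t}=-Q\one_{X<-t}$. Therefore,
$\|D\one_{|X|>t}\|\leq\min\{1,2\delta/t\}$, and
$$
\|DX^2\|\leq\int_0^12t\,\|D\one_{|X|>t}\|\,dt\leq4\delta,\qquad
\|D|X|D\|\leq\int_0^\infty\|D\one_{|X|>t}\|^2\,dt\leq4\delta.
$$
The third bound follows from $-|X|\leq X\leq|X|$. The last one follows from Lemma \ref{FAR},
because $P$ commutes with $J$.
\end{proof}

The Hermitian matrix $Q':=JQJ+(1-J)Q(1-J)$ is within $12\delta$ of $Q$. Thus,
$Q_0:=\one_{Q'>1/2}$ commutes with $J$ and $\|Q_0-Q\|\leq24\delta<1/4$. In particular, $P$, $Q$
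and $Q_0$ have the same rank. By Lemma \ref{LOC}, $D_0:=P-Q_0$ satisfies
\begin{equation}\label{D0}
\|[D_0,V]\|+\|D_0X^2\|+\|D_0XD_0\|\leq C\delta.
\end{equation}

\begin{defn}
The index of the cut is the integer $\kappa(U,V):=\tr(JP)-\tr(JQ_0)$.
\end{defn}

The index is additive under direct sums. We will see in the next section that it equals the
winding number when $\delta$ is small.

\begin{thm}\label{TRUNC}
If $\kappa(U,V)=0$, there is a unitary matrix $\tilde U$ such that
$$
[\tilde U,P]=0,\qquad \|[\tilde U,V]\|\leq C\delta,\qquad \|(\tilde U-U)X^2\|\leq C\delta.
$$
\end{thm}

\begin{proof}
The matrix $D_0^2$ commutes with $P$, $Q_0$ and $J$. The matrix
$$
Z:=Q_0P+(1-Q_0)(1-P)=1+(2Q_0-1)D_0
$$
commutes with $D_0^2$ and $J$, and satisfies $ZP=Q_0Z$ and $Z^*Z=ZZ^*=1-D_0^2$. Fix
$f\in C_c^\infty(\R)$ with $f(t)=(1-t)^{-1/2}$ on $[0,1/2]$, and let
$$
E:=\one_{D_0^2\geq1/2},\qquad E_+:=EJ,\qquad E_-:=E(1-J).
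$$

On $\ran(1-E)$, the matrix $Zf(D_0^2)$ is unitary, commutes with $J$ and conjugates $P$ into
$Q_0$. By hypothesis, $P$ and $Q_0$ have the same rank on $\ran J$, and hence also on
$\ran(1-J)$. Subtracting, we find that they have the same rank on each of the spaces
$\ran E_\pm$. Choose unitary operators $W_\pm$ on these spaces which conjugate $P$ into $Q_0$,
and extend them by zero. Then,
$$
W:=Zf(D_0^2)(1-E)+W_++W_-
$$
is unitary and $WPW^*=Q_0$. We can write
\begin{equation}\label{W}
W=Zf(D_0^2)+R_++R_-,\qquad R_\pm=E_\pm R_\pm E_\pm,\qquad \|R_\pm\|\leq C.
\end{equation}

Let us see that $R_\pm$ is concentrated at the point $\pm1$. From (\ref{D0}),
$$
\|XE\|\leq2\|XD_0^2\|\leq2\|D_0XD_0\|+2\|[X,D_0]\|\leq C\delta.
$$
Since $|z\mp1|\leq\sqrt2\,|\im z|$ for $z\in\T$ with $\pm\re z\geq0$, both $(V\mp1)E_\pm$ and
$(V^*\mp1)E_\pm$ have norm at most $C\delta$. Therefore,
$$
\|[R_\pm,V]\|=\|[R_\pm,V\mp1]\|\leq C\delta,\qquad \|R_\pm X^2\|\leq C\delta.
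$$
As for the first term of (\ref{W}), its commutator with $V$ has norm at most $C\delta$ by
(\ref{LIP}) and (\ref{D0}). Since $f(0)=1$, we also have $Zf(D_0^2)-1=BD_0$ with $\|B\|\leq C$.
Using (\ref{D0}) again, we conclude that
$$
\|[W,V]\|\leq C\delta,\qquad \|(W-1)X^2\|\leq C\delta.
$$

Finally, $W_0:=(QQ_0+(1-Q)(1-Q_0))(1-(Q-Q_0)^2)^{-1/2}$ is unitary, conjugates $Q_0$ into $Q$,
and $\|W_0-1\|\leq C\delta$. The matrix $\tilde U:=UW_0W$ satisfies
$\tilde UP\tilde U^*=UQU^*=P$ and the two required estimates.
\end{proof}

\begin{rem}
The blocks of $\tilde U$ on $\ran P$ and $\ran(1-P)$ are the analogues of the finite and
co-finite unitary truncations of \cite{CMV}, and the free choice of $W_\pm$ replaces their
parameter $u\in\T$. That an index governs the splitting of a band unitary is known from
\cite{Ki,GNVW}. The use of a pair of projections \cite{ASS} to perform the splitting appears in
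the theory of quantum walks \cite{CGG}. What we need in addition are the two estimates of order
$\delta$, for a matrix which is not exactly banded.
\end{rem}

\section{Unitary truncations and the distance to the commuting pairs}

The only deep result that we use is the following one.

\medskip
\noindent{\bf Theorem A.} \cite[Theorem 1.1]{KS} {\it There is an absolute constant $C$ such
that, for every square complex matrix $A$, some normal matrix $N$ satisfies
$\|A-N\|\leq C\|[A^*,A]\|^{1/2}$.}
\medskip

It settles the case where $V$ has a large spectral gap. Reductions of this kind are known
\cite{Os,HL,DHK}, and we include the short proof.

\begin{prop}\label{GAP}
Let $U,V$ be unitary with $\|[U,V]\|\leq\delta$. If the spectrum of $V$ lies in an arc of length
$3\pi/2$, there is a commuting unitary pair within $C\delta^{1/2}$ of $(U,V)$.
\end{prop}

\begin{proof}
We can suppose that $\delta$ is small and, multiplying $V$ by a scalar, that $V=e^{iH}$ with
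$\|H\|\leq3\pi/4$. Then $H$ is a fixed smooth function of $V$, so $\|[U,H]\|\leq C\delta$. Let
$B:=H+4$ and $A:=UB$. We have $1\leq B\leq7$ and $\|[A^*,A]\|=\|B^2-UB^2U^*\|\leq C\delta$.

The normal matrix $N$ of Theorem A is invertible, and the factors of its polar decomposition
$N=U'B'$ commute. The matrix $(B'-B)B+B'(B'-B)=N^*N-A^*A$ has norm at most $C\delta^{1/2}$, so
(\ref{SYL}) gives $\|B'-B\|\leq C\delta^{1/2}$. From $(U'-U)B=N-A-U'(B'-B)$ we get
$\|U'-U\|\leq C\delta^{1/2}$. The required pair is $(U',e^{i(B'-4)})$.
\end{proof}

The second kind of truncation that we need is made on an almost invariant subspace. Given an
orthogonal projection $\Pi$, we denote by $U[\Pi]$ the restriction of $\Pi U$ to $\ran\Pi$ and,
when it is invertible, by $U_\Pi$ the unitary factor of its polar decomposition. The important
feature of the next estimate is that it is quadratic in $\epsilon$ (compare \cite{HL}).

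\begin{lem}\label{QUAD}
If $U,V$ are unitary and $\|[U,\Pi]\|,\|[V,\Pi]\|\leq\epsilon\leq1/2$, then
$$
\|U_\Pi-U[\Pi]\|,\ \|V_\Pi-V[\Pi]\|\leq\epsilon^2,\qquad
\|[U_\Pi,V_\Pi]\|\leq\|[U,V]\|+6\epsilon^2.
$$
\end{lem}

\begin{proof}
On $\ran\Pi$ we have $1-U[\Pi]^*U[\Pi]=\Pi U^*(1-\Pi)U\Pi$, whose norm is at most $\epsilon^2$.
This gives the bound for $U_\Pi$, and the one for $V_\Pi$ is analogous. Moreover,
$$
[U[\Pi],V[\Pi]]=\Pi[U,V]\Pi-\Pi U(1-\Pi)V\Pi+\Pi V(1-\Pi)U\Pi
$$
has norm at most $\|[U,V]\|+2\epsilon^2$. Passing to the unitary factors adds at most
$4\epsilon^2$.
\end{proof}

Now we combine the two truncations.

\begin{prop}\label{TWO}
If $U,V$ are unitary, $\|[U,V]\|\leq\delta$ with $\delta$ small, and $\kappa(U,V)=0$, there is a
commuting unitary pair within $C\delta^{1/2}$ of $(U,V)$.
\end{prop}

\begin{proof}
Let $\tilde U$ be given by Theorem \ref{TRUNC}. The pair $(\tilde U,V)$ is the direct sum of its
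restrictions to $\ran P$ and $\ran(1-P)$, and on each of them the spectrum of $V$ lies in a
half-circle. Proposition \ref{GAP} provides commuting unitary matrices $U_1,V_1$ with
$$
\|U_1-\tilde U\|+\|V_1-V\|\leq C\delta^{1/2}.
$$

The error $T:=U-\tilde U$ need not be small. However, $\|T\|\leq2$, so Theorem \ref{TRUNC} gives
$$
\|[T,V_1]\|+\|T(\im V_1)^2\|\leq C\delta^{1/2}.
$$
Let $\Pi:=\one_{\re V_1\geq0}$. By Lemma \ref{FAR} applied to $V_1$,
$\|[T,\Pi]\|\leq C\delta^{1/2}$. Since $\Pi$ commutes with $U_1$ and $V_1$, the original matrices
satisfy
$$
\|[U,\Pi]\|+\|[V,\Pi]\|\leq C\delta^{1/2}.
$$

By Lemma \ref{QUAD}, the pair $(U_\Pi\oplus U_{1-\Pi},V_\Pi\oplus V_{1-\Pi})$ is within
$C\delta^{1/2}$ of $(U,V)$ and its commutator has norm at most $C\delta$. The matrices $V_\Pi$
and $V_{1-\Pi}$ are within $C\delta^{1/2}$ of the corresponding restrictions of $V_1$, whose
spectra lie in half-circles. So, for small $\delta$, Proposition \ref{GAP} applies to both
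summands, and this finishes the proof.
\end{proof}

To identify the index it is enough to compute it for Voiculescu's matrices.

\begin{ex}\label{CLOCK}
Let $m\geq8$ and define $Ve_j=e^{2\pi ij/m}e_j$, $U_\pm e_j=e_{j\mp1}$, $j\in\Z/m\Z$. Then
$U_\pm VU_\pm^*V^*=e^{\pm2\pi i/m}$, so $\omega(U_\pm,V)=\pm1$ and the commutator tends to zero
as $m\to\infty$. The projection $Q$ is diagonal, hence $Q_0=Q$. Among the indices $|j|\leq m/4$
selected by $J$, the projection $P$ selects $j\geq0$ and $Q$ selects $j\geq\pm1$. Thus,
$\kappa(U_\pm,V)=\pm1$ for large $m$.
\end{ex}

\begin{thm}\label{TORUS}
There is an absolute constant $C$ with the following property. If $U,V\in U(n)$, $\|[U,V]\|<2$
and $\omega(U,V)=0$, there are commuting $U',V'\in U(n)$ such that
$$
\|U-U'\|+\|V-V'\|\leq C\,\|[U,V]\|^{1/2}.
$$
\end{thm}

\begin{proof}
We can suppose that $\delta:=\|[U,V]\|$ is positive and small. Let $k:=\kappa(U,V)$. Add to
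$(U,V)$ a direct sum of $|k|$ pairs from Example \ref{CLOCK}, with index $-\sg k$ and with $m$ so
large that their commutators have norm at most $\delta$. The resulting pair has index $0$ and
winding number $\omega(U,V)-k$. By Proposition \ref{TWO} and (\ref{HOM}), this winding number is
zero. Hence $k=\omega(U,V)=0$, and Proposition \ref{TWO} applies to $(U,V)$ itself.
\end{proof}

\begin{ex}\label{SHARP}
The exponent in (\ref{MAIN}) is optimal for every $g$.

Let $\sigma_1,\sigma_2$ be the first two Pauli matrices, $\rho(a_1)=e^{it\sigma_1}$,
$\rho(b_1)=e^{it\sigma_2}$, and let $\rho$ send the other generators to $1$. For small $t>0$,
$\|\rho(r)-1\|=2\sin^2t$ and $\omega(\rho)=0$. If $d(\rho,\rho')\leq ct$ with $c\leq1$, expanding
each commutator to second order gives
$$
\rho'(r)=1-t^2[\sigma_1,\sigma_2]+O(ct^2)+O(t^3).
$$
This is different from $1$ when $c$ and $t$ are small.
\end{ex}

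\section{Surfaces of higher genus and the distance to the representations}

For $g\geq2$ we will correct $\rho(r)$ by means of many small random perturbations. Their mean
acts on $\rho(r)$ through the first derivative of the relation, and their covariance acts through
the second one. The main point is to show that these two effects together can produce any
traceless correction, with bounds independent of $n$. The description of the derivatives by the
Fox calculus and the cup product is classical \cite{Go}. Random walks whose covariance is chosen
at each step to respect given constraints are borrowed from discrepancy theory \cite{Ba,LM}.

Write $r=s_1\cdots s_\ell$, $\ell:=4g$, where each $s_j$ is a generator or the inverse of one,
and let $w_j:=s_1\cdots s_j$, $w_0:=1$. Let $j'$ be the position of the letter $s_j^{-1}$. Then,
\begin{equation}\label{PAIR}
w_{j'}w_{j-1}^{-1}=w_{j'-1}w_j^{-1},\qquad 1\leq j\leq\ell.
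\end{equation}
The map $\sigma(j):=(j+1)'$, $0\leq j<\ell$, runs through all the indices:
\begin{equation}\label{ORBIT}
0\mapsto3\mapsto2\mapsto1\mapsto4\mapsto7\mapsto6\mapsto5\mapsto8\mapsto\cdots\mapsto\ell.
\end{equation}
We define an $\ell\times2g$ matrix $\Phi$ over the group algebra of $F$, with columns indexed by
the generators. If $s_j$ is the generator $s$, then $\Phi_{j,s}:=w_{j-1}$ and
$\Phi_{j',s}:=-w_{j'}$. The other entries are zero, so $\Phi^*\Phi=2$. We also set
$$
\partial:=(1,\dots,1)\,\Phi,\qquad N:=(\sg(j-k))_{j,k=1}^\ell,\qquad \Omega:=i\,\Phi^*N\Phi.
$$
The matrix $\Omega$ is Hermitian.

Let $\cH$ be the space of $n\times n$ matrices with the inner product $(A,B):=\tr(A^*B)$, and let
$\cE\subset\cH^{2g}$ be the real subspace of tuples of Hermitian matrices. For $x\in\cE$ we write
$\|x\|:=\max_s\|x_s\|$. A homomorphism $\rho$ defines a unitary representation
$\hat wA:=\rho(w)A\rho(w)^*$ of $F$ on $\cH$. The hat also denotes its extension to matrices over
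the full group $C^*$-algebra $C^*(F)$.

Given $x\in\cE$, let $\rho^x(s):=e^{ix_s}\rho(s)$. Moving the exponentials to the left we get
$\rho^x(r)=e^{iz_1}\cdots e^{iz_\ell}\rho(r)$, where $z:=\hat\Phi x$. Hence, uniformly in $\rho$,
\begin{equation}\label{TAYLOR}
\begin{gathered}
\rho^x(r)=\Big(1+i\hat\partial x+iq(x)-\tfrac12(\hat\partial x)^2+O(\|x\|^3)\Big)\rho(r),\\
q(x):=\frac i2\sum_{j<k}[z_j,z_k].
\end{gathered}
\end{equation}
Both $\hat\partial x$ and $q(x)$ are Hermitian and traceless.

The first lemma is a version of the vanishing of the signature of a surface with flat unitary
coefficients. A state is extended to square matrices by adding its values on the diagonal
entries.

\begin{lem}\label{SIGN}
The image of $\Omega$ in $M_{2g}(C^*(\Gamma_g))$ is invertible, and
$\tau(\one_{\Omega>0})=g$ for every tracial state $\tau$ on $C^*(\Gamma_g)$.
\end{lem}

\begin{proof}
Let $S$ be the scalar matrix given by $Se_j=e_{j+1}$ for $j<\ell$ and $Se_\ell=-e_1$. Then
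$S^\ell=-1$ and $N=S+\dots+S^{\ell-1}=(1+S)(1-S)^{-1}$.

Consider the projection $p:=\Phi\Phi^*/2$. By (\ref{PAIR}), the non-zero entries of $1-2p$ are
$w_{j'}w_{j-1}^{-1}$, at the positions $(j',j)$, $1\leq j\leq\ell$. Since $w_\ell=w_0$ in
$\Gamma_g$, we get $(1-2p)S=\Delta S'\Delta^*$, where $\Delta$ is diagonal with entries
$w_1,\dots,w_\ell$, $S'e_j=e_{\sigma(j)}$ for $j<\ell$, and $S'e_\ell=-e_{\sigma(0)}$. By
(\ref{ORBIT}), a permutation matrix conjugates $S$ into $S'$. So, $(1-2p)S=WSW^*$ for a unitary
$W$.

For $t\in[0,1]$ let $N_t:=(1+tS)(1-tS)^{-1}$. Then,
$$
X_t:=pN_t+1-p=(1-t(1-2p)S)(1-tS)^{-1}=W(1-tS)W^*(1-tS)^{-1}.
$$
Thus, $X_t$ is invertible and $\tau(X_t^{-1}\dot X_t)=0$, because this logarithmic derivative is
additive on products. On the other hand,
$$
X_t=\big(1+pN_t(1-p)\big)\big(pN_tp+1-p\big).
$$
The first factor is invertible, and its logarithmic derivative $p\dot N_t(1-p)$ has trace zero.
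The isometry $\Phi/\sqrt2$ identifies the corner $pN_tp$ with $A_t:=\Phi^*N_t\Phi/2$. Therefore,
$A_t$ is invertible and $\tau(A_t^{-1}\dot A_t)=0$.

Since $\re N_t\geq0$, the spectrum of $A_t$ lies in $\{\re z\geq0\}\setminus\{0\}$, so the
principal logarithm of $A_t$ is defined, and
$\frac d{dt}\tau(\log A_t)=\tau(A_t^{-1}\dot A_t)=0$. As $A_0=1$ and $A_1=-i\Omega/2$, we find
that $\Omega$ is invertible and $0=\im\tau(\log A_1)=-\frac\pi2\tau(\sg\Omega)$. The identity
matrix has trace $2g$, and the result follows.
\end{proof}

For $0<\eta\leq1$, the admissible covariances form the compact convex set $\cC(\rho,\eta)$ of
symmetric operators $\Sigma$ on $\cE$ such that
$$
0\leq\Sigma\leq1,\qquad \hat\partial\,\Sigma\,\hat\partial^*\leq\eta^2.
$$
We denote by $q(\Sigma)$ the mean of $q(x)$ for a centred random vector $x\in\cE$ with covariance
$\Sigma$. It depends only on $\Sigma$, and does so linearly. We will need the following
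inequality.

\medskip
\noindent{\bf Theorem B.} \cite{Ko}, \cite[Section X.2]{Bh} {\it For square matrices $A,B$ of
the same order,
$$
\||A|-|B|\|_1\leq\big(2\,\|A+B\|_1\|A-B\|_1\big)^{1/2}.
$$}

The next lemma shows that the second derivative is effective in the almost invariant directions.

\begin{lem}\label{KEY}
Let $g\geq2$. There are $\theta,c\in(0,1)$, depending only on $g$, with the following property.
Let $\|\rho(r)-1\|\leq\theta$, $0<\eta\leq1$, and let $K\neq0$ be a traceless Hermitian matrix
such that $\|[K,\rho(s)]\|_1\leq\theta\eta\|K\|_1$ for every generator $s$. Then, for some
$\Sigma\in\cC(\rho,\eta)$,
$$
\tr(Kq(\Sigma))\geq c\,n\|K\|_1.
$$
\end{lem}

\begin{proof}
The constants $C$ in this proof do not depend on $\theta$. We write $\Tr$ for the trace of
operators on powers of $\cH$.

The operator $\cK:=[K,\cdot\,]$ on $\cH$ is Hermitian. If $k_1,\dots,k_n$ are the eigenvalues of
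$K$, those of $\cK$ are the differences $k_a-k_b$. Since $K$ is traceless,
$$
\mu:=\|\cK\|_1=\sum_{a,b}|k_a-k_b|\geq n\|K\|_1.
$$
The positive part $\cK_+$ has trace $\mu/2$, so $\tau(T):=2\mu^{-1}\Tr(\cK_+T)$ is a state. We
let $\cK$ act diagonally on the powers of $\cH$ and, for $T\colon\cH^a\to\cH^b$ with
$a,b\leq\ell$, we set
$$
\langle T\rangle:=\mu^{-1}\|\cK T-T\cK\|_1,\qquad
T^\sharp:=\begin{pmatrix}0&T^*\\T&0\end{pmatrix}.
$$
Notice that $\langle T^*\rangle=\langle T\rangle$ and
$\langle TT'\rangle\leq\langle T\rangle\|T'\|+\|T\|\langle T'\rangle$. For a generator $s$,
$\cK-\hat s\cK\hat s^*$ is the commutator with $K-\rho(s)K\rho(s)^*$, so its trace norm is at most
$2n\|[K,\rho(s)]\|_1$. Hence,
\begin{equation}\label{SMALL}
\langle\hat s\rangle+\langle\hat\Phi\rangle+\langle\hat\partial\rangle
+\langle\hat\Omega\rangle\leq C\theta\eta.
\end{equation}

Let us show first that $\tau$ is almost a trace. If $T$ is a contraction, Theorem B applied to
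$\cK$ and $e^{iT^\sharp}\cK e^{-iT^\sharp}$ gives
$\|[|\cK|,e^{iT^\sharp}]\|_1\leq C\mu\langle T\rangle^{1/2}$. Since $T^\sharp$ is a fixed smooth
function of $e^{iT^\sharp}$, $2\cK_+=\cK+|\cK|$ and $\langle T\rangle\leq C$, we obtain from
(\ref{LIP}) that $\|\cK_+T-T\cK_+\|_1\leq C\mu\langle T\rangle^{1/2}$. Therefore,
\begin{equation}\label{TRACE}
|\tau(TT')-\tau(T'T)|\leq C\langle T\rangle^{1/2}\|T'\|,\qquad \|T\|\leq1.
\end{equation}

By Lemma \ref{SIGN}, we can fix $c_0\in(0,1)$ and $\chi\in C_c^\infty(\R)$, $0\leq\chi\leq1$,
which vanishes on $(-\infty,c_0]$ and equals $1$ on the positive spectrum of $\Omega$ in
$M_{2g}(C^*(\Gamma_g))$. Let $A:=\chi(\hat\Omega)$. We claim that, if $\theta$ is small,
\begin{equation}\label{DIM}
\tau(A^2)\geq g-\tfrac14.
\end{equation}
Otherwise, take a sequence of counterexamples with $\theta\to0$, and a weak-$*$ limit point
$\tau_\infty$ of the corresponding states $w\mapsto\tau(\hat w)$ on $C^*(F)$. It is tracial by
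(\ref{SMALL}) and (\ref{TRACE}). Since $\|\hat r-1\|\leq2\theta$, the element $r-1$ belongs to
the closed two-sided ideal $\{w:\tau_\infty(w^*w)=0\}$, so $\tau_\infty$ factors through
$C^*(\Gamma_g)$. Then $\tau_\infty(\chi(\Omega)^2)=g$ by Lemma \ref{SIGN}, a contradiction.

Now we impose the constraint on $\hat\partial$. Define
$$
T:=\eta^{-1}\hat\partial A,\qquad B:=A(1+T^*T)^{-1/2},\qquad G:=T(1+T^*T)^{-1/2}A.
$$
The operators $B$ and $G$ are contractions, and
$$
\|\hat\partial B\|\leq\eta,\qquad BB^*=A^2-G^*G,\qquad B^*\hat\Omega B\geq c_0B^*B.
$$
By (\ref{LIP}) and (\ref{SMALL}), $\langle A\rangle\leq C\theta\eta$, so
$\langle T\rangle\leq C\theta$. Applying (\ref{LIP}) to $T^\sharp$ and the functions
$(1+t^2)^{-1/2}$ and $t(1+t^2)^{-1/2}$, we get $\langle B\rangle+\langle G\rangle\leq C\theta$,
with $C$ independent of $\eta$. The contraction $GG^*$ acts on a single copy of $\cH$, hence
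$\tau(GG^*)\leq1$. From (\ref{TRACE}) and (\ref{DIM}), for small $\theta$,
\begin{equation}\label{EULER}
\tau(B^*B)\geq\tau(A^2)-\tau(GG^*)-C\theta^{1/2}\geq g-\tfrac32\geq\tfrac12.
\end{equation}

It remains to build the covariance. For Hermitian $z_j,z_k$ we have
$\tr(K[z_j,z_k])=-(z_j,\cK z_k)$, which is antisymmetric in $j,k$. Thus,
$$
4\tr(Kq(x))=(x,Mx),\quad x\in\cE,\qquad M:=i\,\hat\Phi^*\cK N\hat\Phi.
$$
The operator $M$ is Hermitian. Both $M$ and $\hat\partial$ commute with the antiunitary involution
$\iota$ that takes the adjoint of each component. Let $E:=\one_{\cK>0}$, and let $\Sigma$ be the
restriction to $\cE$ of $\frac12(BEB^*+\iota BEB^*\iota)$. Then $\Sigma\in\cC(\rho,\eta)$ and
$4\tr(Kq(\Sigma))=\Tr(EB^*MB)$. Since $\langle B^*\hat\Phi^*\rangle\leq C\theta$, we have
$\|B^*MB-\cK B^*\hat\Omega B\|_1\leq C\theta\mu$. Using $E\cK=\cK_+$ and (\ref{EULER}),
$$
4\tr(Kq(\Sigma))\geq\frac\mu2\,\tau(B^*\hat\Omega B)-C\theta\mu
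\geq\Big(\frac{c_0}4-C\theta\Big)\mu.
$$
For small $\theta$ this gives the result with $c=c_0/32$.
\end{proof}

From now on $g\geq2$, $\theta$ and $c$ are fixed as above, and $C_1:=\max\{2\ell/\theta,1/c\}$.

\begin{prop}\label{ONTO}
Let $\|\rho(r)-1\|\leq\theta$ and $0<\eta\leq1$. Every traceless Hermitian matrix $h$ with
$\|h\|\leq1$ can be written as
$$
h=\hat\partial y+\frac{C_1}n\,q(\Sigma),\qquad y\in\cE,\quad\|y\|\leq\frac{C_1}\eta,\quad
\Sigma\in\cC(\rho,\eta).
$$
\end{prop}

\begin{proof}
The matrices of this form make up a compact convex set of traceless Hermitian matrices. If $h$ is
outside it, there is a traceless Hermitian $K\neq0$ such that
\begin{equation}\label{SEP}
\tr(K\hat\partial y)+\frac{C_1}n\tr(Kq(\Sigma))<\tr(Kh)\leq\|K\|_1
\end{equation}
for all admissible $y$ and $\Sigma$. Taking $\Sigma=0$ and optimizing in $y$, we see that each
component of $\hat\partial^*K$ has trace norm at most $\beta:=\eta\|K\|_1/C_1$.

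Let $K_j:=\hat w_j^{-1}K$. The components of $\hat\partial^*K$ are the differences
$K_{j-1}-K_{j'}$ for which $s_j$ is a generator. The isometry $\hat s_j^{-1}$ takes such a
difference to $K_j-K_{j'-1}$. Hence, $\|K_j-K_{\sigma(j)}\|_1\leq\beta$ for $0\leq j<\ell$, and
(\ref{ORBIT}) gives $\|K_j-K\|_1\leq\ell\beta$ for all $j$. Since $K_j=\hat s_j^{-1}K_{j-1}$,
$$
\|[K,\rho(s_j)]\|_1=\|\hat s_j^{-1}K-K\|_1\leq2\ell\beta\leq\theta\eta\|K\|_1.
$$
The covariance provided by Lemma \ref{KEY}, together with $y=0$, contradicts (\ref{SEP}).
\end{proof}

To follow the random walk in operator norm we use an elementary concentration bound. Let
$\zeta_0,\dots,\zeta_{m-1}$ be independent vectors in $\cE$ whose coordinates in a fixed
orthonormal basis are independent symmetric signs. An object with index $k$ is called predictable
if it is a function of $\zeta_0,\dots,\zeta_{k-1}$.

\begin{lem}\label{CONC}
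Let $v,t>0$ and $Z_k:=\Lambda_k\zeta_k$, where $\Lambda_k$ is a predictable linear map from $\cE$
to the Hermitian matrices, with norm at most $(v/nm)^{1/2}$ for the Hilbert space norms. Let
$U_k,V_k$ be predictable unitary matrices. Then,
$$
\Big\|\sum_{k<m}U_k\big(iZ_k-\tfrac12Z_k^2\big)V_k\Big\|\leq t\sqrt v+2v
$$
outside an event of probability at most $(9^4e^{-t^2/8})^n+o(1)$, as $m\to\infty$ with $n,v$
fixed.
\end{lem}

\begin{proof}
Let $\Xi:=\sum_kiU_kZ_kV_k$. For unit vectors $u,u'\in\C^n$, $\re(iu^*U_kZ_kV_ku')$ is a
predictable linear function of $\zeta_k$ with norm at most $(v/nm)^{1/2}$. Successive conditioning
and $\cosh a\leq e^{a^2/2}$ show that the mean of $\exp(\lambda\re(u^*\Xi u'))$ is at most
$\exp(\lambda^2v/2n)$. So, $\re(u^*\Xi u')>t\sqrt v/2$ has probability at most $e^{-nt^2/8}$. The
unit sphere of $\C^n$ has a $1/4$-net with at most $9^{2n}$ points, and $\|\Xi\|$ is at most twice
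the maximum of $\re(u^*\Xi u')$ over this net. Hence, $\|\Xi\|>t\sqrt v$ has probability at most
$9^{4n}e^{-nt^2/8}$.

The real linear map $Z\mapsto Zu$ from $\cH$ to $\C^n$ has squared Hilbert--Schmidt norm $2n$.
Therefore, the conditional mean of $u^*Z_k^2u$ is at most $2v/m$, and the conditional means of the
quadratic terms contribute at most $v$ to the norm of the sum. What is left is a sum of $m$
martingale differences of size $O(1/m)$, which tends to zero in mean square.
\end{proof}

\begin{prop}\label{STEP}
Let $\delta>0$ and $\|\rho(r)-1\|+2\delta\leq\theta$. For every traceless Hermitian $h$ with
$\|h\|\leq\delta$, there is $\rho'$ such that
$$
d(\rho,\rho')\leq C\delta^{1/2},\qquad \|\rho'(r)-e^{ih}\rho(r)\|\leq\delta/4.
$$
\end{prop}

\begin{proof}
Fix $t$ with $9^4e^{-t^2/8}\leq1/(4g+2)$, and then $\epsilon\in(0,1)$ with
$t\epsilon\sqrt{C_1}+2C_1\epsilon^2\leq1/8$. Both depend only on $g$. Let
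$\eta:=\epsilon\delta^{1/2}$, and let $m$ be a large integer. In this proof the symbols $O$ and
$o$ refer to $m\to\infty$ with $n$ and $\delta$ fixed.

Start with $\rho_0:=\rho$. As long as $k<m$ and $\|\rho_k(r)-1\|\leq\theta$, apply Proposition
\ref{ONTO} to $\rho_k$ and $h/\delta$, obtaining $y_k$ and $\Sigma_k$, and set
$$
\xi_k:=\Big(\frac{C_1\delta}{nm}\Big)^{1/2}\Sigma_k^{1/2}\zeta_k,\qquad
x_k:=\frac\delta m\,y_k+\xi_k,\qquad \rho_{k+1}:=\rho_k^{x_k}.
$$
Let $\nu\leq m$ be the index at which this process stops, and put $\xi_k:=0$ for $k\geq\nu$. The
probability space is finite, and the event $k<\nu$ is predictable. We write $\hat\partial_k$ and
$q_k$ for the maps associated with $\rho_k$.

For $k<\nu$ and each generator $s$,
$$
\rho_{k+1}(s)-\rho_k(s)=
\Big(\frac{i\delta}m\,y_{k,s}+i\xi_{k,s}-\tfrac12\xi_{k,s}^2\Big)\rho_k(s)+O(m^{-3/2}).
$$
By the choice of $y_k$ and $\Sigma_k$,
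$$
\gamma_k:=\frac\delta m\,\hat\partial_ky_k+q_k(\xi_k)-\frac hm
$$
has conditional mean zero, and it is $O(1/m)$. From (\ref{TAYLOR}), the matrices
$R_k:=e^{-ikh/m}\rho_k(r)$ satisfy
$$
R_{k+1}-R_k=e^{-ikh/m}
\Big(i\hat\partial_k\xi_k-\tfrac12(\hat\partial_k\xi_k)^2+i\gamma_k\Big)\rho_k(r)+O(m^{-3/2}).
$$

We add these identities over $k<\nu$. The remainders contribute $O(m^{-1/2})$, and the sum of the
terms containing $\gamma_k$ tends to zero in mean square. Lemma \ref{CONC} applies to
$\xi_{k,s}$ with $v=C_1\delta$. It also applies to $\hat\partial_k\xi_k$ with
$v=C_1\delta\eta^2$, because $\|\hat\partial_k\Sigma_k^{1/2}\|\leq\eta$. The $2g+1$ exceptional
events have total probability at most $1/2+o(1)$. So, for large $m$, there is an outcome for which
\begin{align*}
d(\rho,\rho_\nu)&\leq C_1\delta/\eta+t\sqrt{C_1\delta}+2C_1\delta+o(1)\leq C\delta^{1/2},\\
\|R_\nu-\rho(r)\|&\leq t\eta\sqrt{C_1\delta}+2C_1\delta\eta^2+o(1)\leq\delta/4.
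\end{align*}
For this outcome $\|\rho_\nu(r)-1\|\leq\|\rho(r)-1\|+\delta+\delta/4\leq\theta$. Therefore
$\nu=m$, and $\rho':=\rho_m$ has the required properties.
\end{proof}

Iterating the proposition we obtain the main result of this section.

\begin{thm}\label{GENUS}
For each $g\geq2$ there is a constant $C_g$ with the following property. If
$\rho\colon F\to U(n)$ and $\delta:=\|\rho(r)-1\|<2$, there is $\rho'\colon F\to U(n)$ such that
$$
\rho'(r)=e^{2\pi i\omega(\rho)/n},\qquad d(\rho,\rho')\leq C_g\,\delta^{1/2}.
$$
\end{thm}

\begin{proof}
Let $\alpha:=2\pi\omega(\rho)/n$. Some $\rho'$ satisfies $\rho'(r)=e^{i\alpha}$: send $a_1$ to the
cyclic shift $e_j\mapsto e_{j-1}$, $b_1$ to the diagonal matrix with entries $e^{ij\alpha}$, and
the other generators to $1$. So, we can suppose that $\delta$ is positive and small.

Since $\alpha$ is the mean of the arguments of the eigenvalues of $\rho(r)$, we have
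$|e^{i\alpha}-1|\leq\delta$ and $\rho(r)=e^{i(\alpha-h_0)}$, with $h_0$ traceless and
$\|h_0\|\leq\pi\delta$. Let $\delta_j:=2^{-j}\pi\delta$ and $\rho_0:=\rho$. Suppose that
$\rho_j(r)=e^{i(\alpha-h_j)}$, with $h_j$ traceless Hermitian and $\|h_j\|\leq\delta_j$. Then
$\|\rho_j(r)-1\|+2\delta_j\leq11\delta\leq\theta$, and Proposition \ref{STEP} gives $\rho_{j+1}$
with
$$
d(\rho_j,\rho_{j+1})\leq C\delta_j^{1/2},\qquad \|\rho_{j+1}(r)-e^{i\alpha}\|\leq\delta_j/4.
$$
Thus, $\rho_{j+1}(r)=e^{i(\alpha-h_{j+1})}$ with $\|h_{j+1}\|\leq\pi\delta_j/8\leq\delta_{j+1}$.
By (\ref{HOM}), $\omega(\rho_{j+1})=\omega(\rho_j)$, which means that $h_{j+1}$ is traceless. The
sequence $(\rho_j)$ converges, and its limit has the required properties because
$\sum_j\delta_j^{1/2}\leq C\delta^{1/2}$.
\end{proof}

Theorems \ref{TORUS} and \ref{GENUS}, together with (\ref{HOM}), give the following alternative.

\begin{cor}
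Let $g\geq1$, $\rho\colon F\to U(n)$ and $\delta:=\|\rho(r)-1\|<2$. The distance from $\rho$ to
the representations of $\Gamma_g$ in $U(n)$ is at most $C_g\delta^{1/2}$ if $\omega(\rho)=0$, and
at least $(2-\delta)/4g$ otherwise.
\end{cor}

\begin{rem}
The hypothesis $g\geq2$ enters only in (\ref{EULER}). The positive part of $\Omega$ has relative
dimension $g$, and the constraint on $\hat\partial$ removes at most one unit. Nothing is left for
the torus, which is why that case requires the truncations of Sections 2 and 3.
\end{rem}

\section{Applications to Wannier bases}

Hastings and Loring \cite{HL} related almost commuting matrices to the existence of localized
orthonormal bases for the occupied states of an insulator. In the periodic case, it is known that
bases with finite second moments exist exactly when the Chern number vanishes \cite{MPPT}. A
similar dichotomy has been conjectured without periodicity (see \cite{MMP}). Theorem \ref{TORUS}
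gives the existence part on finite tori, with bounds independent of their size.

Let $\Lambda:=(\Z/L\Z)^2$, and let $|x-y|$ be the distance in the flat torus $(\R/L\Z)^2$.
Consider a Hermitian operator $H=(H_{xy})$ on $\ell^2(\Lambda;\C^N)$ such that
$$
\sum_{y\in\Lambda}|x-y|\,\|H_{xy}\|\leq v,\qquad\forall x\in\Lambda,
$$
and whose spectrum does not meet an interval $(\lambda,\lambda+\gamma)$, $\gamma>0$. Let
$\Pi:=\one_{H\leq\lambda}$, and let $U$ and $V$ be the multiplications by $e^{2\pi ix_1/L}$ and
$e^{2\pi ix_2/L}$.

By Schur's test, the commutators of $H$ with $U$ and $V$ have norm at most $2\pi v/L$. Applying
(\ref{SYL}) to the off-diagonal blocks of $U$ and $V$, we get
$$
\|[U,\Pi]\|,\ \|[V,\Pi]\|\leq\epsilon:=\frac{2\pi v}{\gamma L}.
$$
Suppose that $L\geq4\pi v/\gamma$. Since $U$ and $V$ commute, Lemma \ref{QUAD} shows that their
unitary truncations satisfy $\|[U_\Pi,V_\Pi]\|\leq6\epsilon^2<2$. The integer
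$\omega(U_\Pi,V_\Pi)$ is the Bott index of $\Pi$.

\begin{thm}
If the Bott index of $\Pi$ vanishes, there are an orthonormal basis $(\psi_k)$ of $\ran\Pi$ and
points $c_k\in(\R/L\Z)^2$ such that
$$
\sum_{x\in\Lambda}|x-c_k|^2\,\|\psi_k(x)\|^2\leq C\,\frac{v^2}{\gamma^2},\qquad\forall k,
$$
where $C$ is an absolute constant.
\end{thm}

\begin{proof}
Theorem \ref{TORUS} provides commuting unitary operators $U',V'$ on $\ran\Pi$ within $C\epsilon$
of $U_\Pi,V_\Pi$. Let $(\psi_k)$ be an orthonormal basis of common eigenvectors, with eigenvalues
$e^{2\pi ic_{k,1}/L}$ and $e^{2\pi ic_{k,2}/L}$. Then,
$$
\|(U-e^{2\pi ic_{k,1}/L})\psi_k\|\leq\|(1-\Pi)U\Pi\|+\|U[\Pi]-U'\|\leq C\epsilon,
$$
and similarly for $V$. The result follows from
$\sum_{j=1,2}|e^{2\pi ix_j/L}-e^{2\pi ic_{k,j}/L}|^2\geq16|x-c_k|^2/L^2$.
\end{proof}

\begin{rem}
With an exponent $a<1/2$ in Theorem \ref{TORUS}, this proof would bound the second moments only by
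a multiple of $L^{2-4a}$. The theorem makes no assertion about exponential decay, nor about the
infinite plane.
\end{rem}

\end{document}
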